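# The divergence operator on arbitrary domains: pressure, solenoidal approximation and the inf–sup condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every open set $\Omega\subset\mathbb R^n$, we show that the negative Sobolev norm of a gradient is comparable to a scalar $K$-functional weighted by Maz'ya's capacitary distance. The constants do not depend on $\Omega$. This settles two classical problems. First, on every open set of finite measure, compactly supported smooth divergence-free fields are dense among the divergence-free fields in $W^{1,p}_0$. Second, we characterize all domains of finite measure on which $\operatorname{div}u=f$ is solvable in $W_0^{1,p}$, by a weighted isoperimetric inequality. Both results hold for all $n\ge2$ and $1<p<\infty$, with no assumption on the boundary.

## 1. Introduction

Throughout, $n\ge2$, $1<p<\infty$ and $q=p/(p-1)$. The set $\Omega\subset\mathbb R^n$ is open, $F=\mathbb R^n\setminus\Omega$, and $d(x)=\operatorname{dist}(x,F)$.

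### Two problems and the known results

Drelichman [Dr] used a distance-weighted $K$-functional to show that sharp fractional Poincaré inequalities are equivalent to the case $s=1$ of
$$\inf_c\|g-c\|_{L^s(\Omega)}\le C\|d\,\nabla g\|_{L^s(\Omega)},\tag{1.1}$$
also in the presence of weights. She notes that a full characterization of the admissible domains is missing. A principal reason for studying (1.1) is its connection with the following problem.

**Problem 1.** For which domains is every $f\in L^p(\Omega)$ of mean zero the divergence of some $u\in W_0^{1,p}(\Omega)^n$?

For $p=2$ this is the inf–sup (Ladyzhenskaya–Babuška–Brezzi) condition for the Stokes system. Acosta, Durán and Muschietti [ADM] proved solvability on John domains. Under an additional separation property, the John condition is necessary for $p<n$ [ADM] and for $p>n$ [JKK]. The case $p=n$ was left open in [JKK]. In general the John condition is not necessary.

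Inequality (1.1) with $s=q$ implies solvability, and the converse holds if $\Omega$ admits Hardy's inequality with the weight $d^{-p}$ [DMRT, Du, JKK]. These results do not give a criterion for domains with small holes or filaments in their complement, where that Hardy inequality can fail.

**Problem 2.** Is $C^\infty_{c,\sigma}(\Omega)=\{w\in C_c^\infty(\Omega)^n:\operatorname{div}w=0\}$ dense in $\{u\in W_0^{1,p}(\Omega)^n:\operatorname{div}u=0\}$ for every bounded domain?

For $p=2$ this is equivalent to uniqueness of the $H_0^1$ velocity in the Stokes problem. The question was studied by Heywood [He] and by Ladyzhenskaya and Solonnikov [LS]; see [Ga, Chapter III]. Density holds on bounded Lipschitz domains [Te], and Heywood showed that it fails on some unbounded domains. Rough planar sets were treated by Šverák [Sv] and by Del Nin and Wu [DW]. The latter obtain density for $p>2$ when, for example, $|\partial\Omega|=0$. For $p\le2$ they require $F$ to be a finite disjoint union of closed sets, each connected or Ahlfors regular. To our knowledge the general case was open even in the plane.

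### Results

For a compact subset $K$ of an open set $U$, let
$$\operatorname{cap}(K,U)=\inf\Big\{\int|\nabla\varphi|^p:\ \varphi\in C_c^\infty(U),\ \varphi\ge1\text{ on }K\Big\}.$$
Define
$$\theta(x,r)=\left(\frac{\operatorname{cap}(F\cap\overline B(x,r),B(x,2r))}{\operatorname{cap}(\overline B(x,r),B(x,2r))}\right)^{\frac1{p-1}},\qquad \rho(x)=\rho_{p,\varepsilon}(x)=\inf\{r>0:\theta(x,r)\ge\varepsilon\}.$$
Thus $0\le\theta\le1$, and $\rho\in[d,\infty]$ is Maz'ya's *capacitary distance*. We use the convention $\infty\cdot0=0$. Put
$$\|\nabla\pi\|_*=\sup\Big\{\int_\Omega\pi\operatorname{div}w:\ w\in C_c^\infty(\Omega)^n,\ \|\nabla w\|_p\le1\Big\},$$
$$\mathcal K_s(\pi)=\inf\big\{\|\pi-g\|_{L^s(\Omega)}+\|\rho\nabla g\|_{L^s(\Omega)}:\ g\in W^{1,s}_{\rm loc}(\Omega)\big\}.$$
In the following theorems $\varepsilon$ is any fixed number in $(0,\varepsilon_0]$, where $\varepsilon_0=\varepsilon_0(n,p)>0$ is chosen in Section 3. The constants $C$ depend only on $n,p,\varepsilon$.

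**Theorem A (pressure decomposition).** *For every open set $\Omega$ and every $\pi\in L^q_{\rm loc}(\Omega)$,*
$$C^{-1}\mathcal K_q(\pi)\le\|\nabla\pi\|_*\le C\,\mathcal K_q(\pi).$$

**Theorem B (solenoidal approximation).** *If $|\Omega|<\infty$, then $C_{c,\sigma}^\infty(\Omega)$ is dense in $\{u\in W_0^{1,p}(\Omega)^n:\operatorname{div}u=0\}$.*

*For an arbitrary open set, let $\mathring W$ be the completion of $C_c^\infty(\Omega)^n$ in the norm $\|\nabla u\|_p$. Then $C^\infty_{c,\sigma}(\Omega)$ is dense in $\{u\in\mathring W:\operatorname{div}u=0\}$ if and only if the following scalar condition holds:*

$(*)$ *for every $g\in W^{1,q}_{\rm loc}(\Omega)$ with $\rho\nabla g\in L^q$, there are $g_j\in L^q(\Omega)\cap W^{1,q}_{\rm loc}(\Omega)$ with $\|\rho\nabla(g-g_j)\|_q\to0$.*

In particular, suppose that $|\Omega|<\infty$ and that $u\in H_0^1(\Omega)^n$ solves $-\Delta u+\nabla\pi=0$, $\operatorname{div}u=0$ in distributions. Then $u=0$.

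**Theorem C (the inf–sup condition).** *For a domain of finite measure, the following are equivalent.*

1. *There is $\mathsf B<\infty$ such that every $f\in L^p(\Omega)$ of mean zero equals $\operatorname{div}u$ for some $u\in W_0^{1,p}(\Omega)^n$ with $\|\nabla u\|_p\le\mathsf B\|f\|_p$.*
2. *(Lions' lemma.) Every $\pi\in L^q_{\rm loc}(\Omega)$ with $\|\nabla\pi\|_*<\infty$ belongs to $L^q(\Omega)$.*
3. *For some, or equivalently every, $s\in[1,\infty)$, there is $\mathsf P_s<\infty$ with $\inf_c\|g-c\|_s\le\mathsf P_s\|\rho\nabla g\|_s$ for all $g\in W^{1,s}_{\rm loc}(\Omega)$.*
4. *There is $\mathsf I<\infty$ such that, whenever $E\subset\Omega$ is open and $\Omega\cap\partial E$ is a smooth hypersurface,*
$$\min(|E|,|\Omega\setminus E|)\le\mathsf I\int_{\Omega\cap\partial E}\rho\,d\mathcal H^{n-1}.$$

*The best constants satisfy*
$$C^{-1}(1+\mathsf P_q)\le\mathsf B\le C(1+\mathsf P_q),\qquad C^{-1}(1+\mathsf I)^{1/q}\le\mathsf B\le C(1+\mathsf I).$$

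**Corollary D.** *Let $\Omega$ be a bounded domain.*

1. *Solvability of the divergence equation for one exponent $p$ implies solvability for every exponent in $(1,p)$.*
2. *Solvability for one $p>n$ is equivalent to solvability for all $p\in(1,\infty)$. It is also equivalent to (1.1) for one, or every, $s\in[1,\infty)$.*
3. *If $\Omega$ has the separation property used in [JKK], then solvability for $p=n$ is equivalent to the John condition.*

### Method

The upper bound in Theorem A follows at once from the capacitary Hardy inequality
$$\|u/\rho\|_{L^p(\Omega)}\le C(n,p)\,\varepsilon^{-1}\|\nabla u\|_p,\qquad u\in C_c^\infty(\Omega).\tag{1.2}$$
This was proved recently in [CX, CF], answering a question of Maz'ya. The appendix gives a short proof for completeness.

The main new result is the lower bound. We test $\nabla\pi$ against fields that carry mass along lines avoiding $F$. Cutting such a field off near $F$ creates an error in its divergence. Three devices control this error.

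- We stretch the cutoff in the direction of the field, which makes the error small. Making one derivative small at the expense of the others is an idea of Bourgain and Brezis [BB]. We implement it with a one-dimensional maximal operator.
- We also cut off wherever the Wiener sum of $F$ is large. This makes the errors summable over all scales.
- A percolation argument compares oscillations at two capacity thresholds. This lets us absorb the error without any assumption on $\Omega$.

## 2. Standard facts about capacity

The constants in this section depend only on $n,p$. See [HKM, Chapters 2 and 6] and [Ma].

**(F1)** The function $\theta$ is upper semicontinuous in $(x,r)$. Hence $\rho$ is Borel on $\Omega$, and $\theta(x,\rho(x))\ge\varepsilon$ if $x\in\Omega$ and $\rho(x)<\infty$. Also, $\theta(x,r)$ is continuous along decreasing sequences of closed sets $F$.

**(F2)** There is $C_1\ge1$ such that $\theta(y,t)\le C_1\theta(x,r)$ whenever $B(y,t)\subset B(x,r)$ and $t\ge r/16$. To see this, multiply a test function by a cutoff and use Friedrichs' inequality in $B(x,2r)$. Friedrichs' inequality also gives $\theta(x,r)\ge c_1>0$ whenever $|F\cap B(x,r)|\ge\frac12|B(x,r)|$.

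**(F3)** (Maz'ya's inequality.) If $v$ is Lipschitz and vanishes on $F\cap\overline B(x,r)$, then
$$\theta(x,r)^{p-1}\int_{B(x,2r)}|v|^p\le Cr^p\int_{B(x,2r)}|\nabla v|^p.$$

**(F4)** (Maz'ya's lower bound for capacitary potentials.) Let $v\ge0$ be a continuous supersolution of the $p$-Laplace equation in $B(x,4r)$, with $v\ge1$ on $F\cap\overline B(x,r)$. Then $v\ge c_0\theta(x,r)$ in $B(x,2r)$, where $0<c_0<1$.

## 3. Local oscillations and the $K$-functional

In Sections 3 and 4 we assume $|\Omega|\le1$. The function $\pi\in L^1(\Omega)$ is extended by zero. We write $M$ for the uncentered Hardy–Littlewood maximal operator over cubes.

For $k\ge0$, let $\mathcal D_k$ be the family of half-open dyadic cubes $Q$ of side $\ell(Q)=2^{-k}$. The center of $Q$ is $x_Q$. For $k\in\mathbb Z$, put
$$r_k=10n\,2^{-k},\qquad\theta_k(x)=\theta(x,r_k).$$
By (F2), $\theta_k\ge c_1$ everywhere when $k\le0$, and
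$$\theta_k(y)\le C_1\theta_{k-1}(x)\qquad\text{if }|x-y|\le r_k.\tag{3.1}$$

Let $m_Q$ be a median of $\pi$ on $Q$. Fix $\lambda=2^{-n-3}$ and $\lambda'=\lambda/(2\cdot3^n)$. For $\mu\in\{\lambda,\lambda'\}$, define
$$\omega_\mu(Q)=\min\big\{a\ge0:\ |\{x\in3Q:|\pi(x)-c|>a\}|\le\mu|Q|\text{ for some }c\in\mathbb R\big\}.$$
If $|\pi-c|\le a$ on more than half of a cube $R$, then $|m_R-c|\le a$. Therefore, for dyadic cubes $R\subset3Q$ of the same size as $Q$,
$$|m_R-m_Q|\le2\omega_\mu(Q),\qquad|\{x\in Q:|\pi-m_Q|>2\omega_\mu(Q)\}|\le\mu|Q|.\tag{3.2}$$

We use two thresholds $\beta,\gamma\in(0,1)$. Call $Q\in\mathcal D_k$ *thin* if $\theta_k(x_Q)\le\beta$, and *very thin* if $\theta_{k-4}(x_Q)\le\gamma$. Set
$$\pi^\sharp=\sup_{Q\text{ thin}}\omega_\lambda(Q)1_Q,\qquad\pi^\flat=\sup_{Q\text{ very thin}}\omega_{\lambda'}(Q)1_Q.$$
By Chebyshev's inequality, both functions are at most $CM\pi$.

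**Lemma 1.** *There is $\beta=\beta(n,p)\in(0,c_1)$ such that, for every $\gamma\in(0,1)$,*
$$\pi^\sharp\le C(n,p,\gamma)\,M\pi^\flat.$$

*Proof.* Let $Q$ be thin, and rescale so that $\ell(Q)=1$. Put $B=B(x_Q,10n)$. Choose a Lipschitz function $0\le u\le1$, supported in $2B$ and equal to $1$ on $F\cap\overline B$, with $\int|\nabla u|^p\le C\beta^{p-1}$. Then $\int|\nabla u|\le C\beta^{1/q}$.

Divide $3Q$ into dyadic cubes $R$ of side $t$, so small that all the balls $B_R=B(x_R,160nt)$ lie in $B$. If $R$ is not very thin, (F3) gives
$$\gamma^{p-1}\int_R(1-u)^p\le Ct^p\int_{2B_R}|\nabla u|^p.$$
So either the mean of $u$ on $R$ is at least $1/2$, or $\int_{2B_R}|\nabla u|^p\ge c\gamma^{p-1}t^{n-p}$. By bounded overlap, there are at most $C\gamma^{1-p}t^{p-n}$ cubes of the second kind.

In each coordinate direction the cubes form $(3/t)^{n-1}$ rows. If a row contains a cube of the first kind, the integral of $|\nabla u|$ over the infinite extension of that row is at least $t^{n-1}/2$. Hence the proportion of rows containing a cube that is not very thin is at most
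$$\kappa=C\beta^{1/q}+C\gamma^{1-p}t^{p-1},\qquad C=C(n,p).$$
Choose $\beta=\beta(n,p)$, and then $t=t(n,p,\gamma)$, so that $n\kappa\le\lambda'$.

Pick two of the cubes independently and uniformly at random. Join them by changing one coordinate at a time. Each of the $n$ rows used is uniformly distributed. So with probability at least $1-\lambda'$, the whole chain is very thin. Thus some cube $R_0$ is joined to all but a proportion $\lambda'$ of the cubes by chains of at most $3n/t$ adjacent very thin cubes.

Let $a$ be the largest value of $\omega_{\lambda'}(R)$ among the very thin cubes of the subdivision. By (3.2), $|\pi-m_{R_0}|\le(6n/t+2)a$ on $3Q$, outside a set of measure at most $2\lambda'3^n=\lambda$. Hence $\omega_\lambda(Q)\le(6n/t+2)a$. Finally, $a\le t^{-n}\int_{3Q}\pi^\flat$. ∎

Fix this $\beta$, and put
$$\tau=\beta/C_1,\qquad\varepsilon_0=\tau/C_1.$$
Call a point $x$ *$k$-good* if $\theta_j(x)\le\tau$ for every $j\ge k-1$. The next lemma adapts the stopping-time proof of Lerner's oscillation formula [Le].

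**Lemma 2.** *There is a function $\Phi\ge0$ with $\|\Phi\|_s\le C(n,s)\|\pi^\sharp\|_s$ for $1<s<\infty$, such that for almost every $x$,*
$$|\pi(x)-m_Q|\le\Phi(x)\quad\text{whenever }x\text{ is }k\text{-good},\ Q\in\mathcal D_k,\ x\in5Q.$$

*Proof.* For a thin cube $R$, let $E_R=\{x\in R:|\pi-m_R|>2\omega_\lambda(R)\}$. Let $\mathcal C(R)$ consist of the maximal dyadic cubes $P\subset R$ with $|P\cap E_R|>2\lambda|P|$. By (3.2), these are proper subcubes of total measure at most $|R|/2$. They cover $E_R$ up to a null set, and they satisfy $|P\cap E_R|\le|P|/4$. Consequently
$$|m_P-m_R|\le2\omega_\lambda(R)\tag{3.3}$$
for every dyadic $P\subset R$ that is not strictly contained in a member of $\mathcal C(R)$.

Let $\mathcal S_0$ be the family of maximal thin cubes. Let $\mathcal S_{i+1}$ consist of the maximal thin subcubes, not necessarily proper, of the members of $\mathcal C(R)$, $R\in\mathcal S_i$. Put
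$$\mathcal S=\bigcup_i\mathcal S_i,\qquad\Phi_0=\sum_{R\in\mathcal S}\omega_\lambda(R)1_R.$$
The sets $R\setminus\bigcup\mathcal C(R)$, $R\in\mathcal S$, are disjoint and have measure at least $|R|/2$. Hence $\int\Phi_0\psi\le2\int\pi^\sharp M\psi$ for $\psi\ge0$. By duality, $\|\Phi_0\|_s\le C\|\pi^\sharp\|_s$.

Let $x,k,Q$ be as in the statement, and let $P\in\mathcal D_k$ contain $x$. By (3.1), $Q$ is thin, and so is every dyadic cube $R$ with $x\in R\subset P$. Let $R_0$ be the smallest member of $\mathcal S$ containing $P$. By minimality, $P$ lies in no member of $\mathcal C(R_0)$.

Define $R_{i+1}$ to be the member of $\mathcal C(R_i)$ containing $x$, as long as there is one. The cubes $R_1,R_2,\dots$ lie in $P$, so they are thin and belong to $\mathcal S$. Outside a fixed null set of points $x$, the sequence ends at a cube $R_I$ with $x\notin E_{R_I}$. Summing (3.3) along the sequence gives $|\pi(x)-m_P|\le4\Phi_0(x)$.

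Some cube of $\mathcal D_k$ lies in $3P\cap3Q$. So (3.2) gives
$$|m_P-m_Q|\le2\omega_\lambda(P)+2\omega_\lambda(Q)\le CM\pi^\sharp(x).$$
Take $\Phi=4\Phi_0+CM\pi^\sharp$. ∎

**Lemma 3.** *If $\varepsilon\le\varepsilon_0$ and $1<s<\infty$, then $\mathcal K_s(\pi)\le C(n,s)\|\pi^\sharp\|_s$.*

*Proof.* For each $k\ge0$, take a smooth nonnegative partition of unity $(\psi_Q)_{Q\in\mathcal D_k}$ with $\operatorname{supp}\psi_Q\subset3Q$ and $|\nabla\psi_Q|\le C2^k$. Put $\pi_k=\sum_{Q\in\mathcal D_k}m_Q\psi_Q$. By Lemma 2, at almost every $k$-good point,
$$|\pi_k-\pi|+2^{-k}|\nabla\pi_k|\le C\Phi.\tag{3.4}$$

Let $Z_k=\{\theta_{k-2}>\tau\}$, so that $Z_0=\mathbb R^n$. Put
$$\chi_k=\min\big(1,(2-2^k\operatorname{dist}(\cdot,Z_k))_+\big).$$
If $x\in\Omega\cap\operatorname{supp}\chi_k$, then (3.1) gives $\theta_{k-3}(x)>\varepsilon_0$. Thus $d(x)\le\rho(x)\le r_{k-3}$. So the family $(\chi_k)$ is locally finite in $\Omega$, and
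$$\sum_{k:\,x\in\operatorname{supp}\chi_k}2^k\le C/\rho(x).\tag{3.5}$$
On $\Omega$, define
$$\xi_k=\chi_k\prod_{j>k}(1-\chi_j),\qquad g=\sum_{k\ge0}\xi_k\pi_k.$$
Since $\chi_0=1$, telescoping gives $\sum_k\xi_k=1$. It also gives $\sum_{k<i}\chi_k\prod_{k<j<i}(1-\chi_j)\le1$ for each $i$. The product rule and (3.5) therefore yield
$$\sum_k|\nabla\xi_k|\le2\sum_k|\nabla\chi_k|\le C/\rho.$$

For $x\in\Omega$, let $k(x)$ be the largest $k$ with $x\in Z_k$. If $k<k(x)$, then $\xi_k$ vanishes near $x$. If $k\ge k(x)$, then $x$ is $k$-good. Moreover,
$$\nabla g=\sum_k\xi_k\nabla\pi_k+\sum_k(\pi_k-\pi)\nabla\xi_k.$$
Now (3.4) and (3.5) give $|g-\pi|+\rho|\nabla g|\le C\Phi$ almost everywhere. ∎

## 4. Cutoff functions

Fix $\varepsilon\le\varepsilon_0$. For $Q\in\mathcal D_k$, put
$$\vartheta_Q=\theta_{k-4}(x_Q)+\gamma2^{-k}.$$
The second term only ensures that $\vartheta_Q>0$.

**Lemma 4.** *For each $Q\in\mathcal D_k$ there is a nonnegative $\eta_Q\in C_c^\infty(B(x_Q,r_{k-6}))$ such that $\eta_Q>1$ on $F\cap\overline{5Q}$ and*
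$$\int|\nabla\eta_Q|^p\le C\vartheta_Q^{p-1}\ell(Q)^{n-p}.\tag{4.1}$$
*Every point $x$ of $D_Q:=5Q\cap\{\eta_Q<1\}\subset\Omega$ is $k$-good and satisfies $\rho(x)\ge\ell(Q)$. Moreover,*
$$\sum_Q\vartheta_Q1_{D_Q}\le C,\tag{4.2}$$
*where the sum runs over all generations. The constants depend only on $n,p,\varepsilon$, and not on $\gamma$.*

*Proof.* Let $B=B(x_Q,r_{k-4})$. Choose a finite union $K$ of closed balls, possibly empty, with
$$F\cap\overline B\subset K\subset2B,\qquad\operatorname{cap}(K,2B)\le C\vartheta_Q^{p-1}\ell(Q)^{n-p}.$$
Let $u$ be the capacitary potential of $K$ in $2B$, extended by zero. It is a supersolution in $2B$, with $0\le u\le1$, $u=1$ on $K$, and $\int|\nabla u|^p=\operatorname{cap}(K,2B)$. It is continuous, because $2B\setminus K$ satisfies the exterior ball condition.

Let $x\in5Q$ and $j\ge k-1$, so that $B(x,4r_j)\subset B$. Put $b_j=\sup_{B(x,4r_j)}(1-u)$. If $b_j>0$, apply (F4) to $1-(1-u)/b_j$. This gives $b_{j+1}\le(1-c_0\theta_j(x))b_j$, which is trivial if $b_j=0$. Hence
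$$1-u(x)\le\exp\Big(-c_0\sum_{j\ge k-1}\theta_j(x)\Big).$$

Let $a=1-e^{-c_0\varepsilon/C_1}$. Take a mollification $\tilde u$ of $u$, supported in $4B$, with $|\tilde u-u|\le a/2$. Set $\eta_Q=2\tilde u/a$. Then (4.1) holds, and $\eta_Q>1$ on $K$. On $D_Q$ we have $u<a$, so
$$\sum_{j\ge k-1}\theta_j(x)<\varepsilon/C_1\qquad(x\in D_Q).\tag{4.3}$$
Thus $x$ is $k$-good. By (F2), $\theta(x,r)<\varepsilon$ for all $r\le r_{k-1}$, so $\rho(x)\ge\ell(Q)$.

To prove (4.2), fix $x$ and let $k_0$ be the first generation containing a cube $Q$ with $x\in D_Q$. Each generation has $5^n$ cubes with $x\in5Q$. By (3.1), (4.3) and $\theta\le1$,
$$\sum_Q\vartheta_Q1_{D_Q}(x)\le5^n\Big(2+C_1\sum_{j\ge k_0-5}\theta_j(x)\Big)\le5^n(2+5C_1).\qquad∎$$

### Clear pairs and the choice of $\gamma$

Call a pair of distinct points $(x,y)\in3Q\times3Q$ *clear* if $\eta_Q\le1/2$ on the whole line through $x$ and $y$.

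Fix $z\neq0$. On a line parallel to $z$ that meets $\{\eta_Q>1/2\}$, the integral of $|\nabla\eta_Q|$ is at least $1/2$. By Fubini's theorem and (4.1), the points of $3Q$ on such lines have measure at most
$$C\ell(Q)\int|\nabla\eta_Q|\le C\vartheta_Q^{1/q}|Q|.$$
Integrating in $z=y-x$, the pairs that are not clear have measure at most $C\vartheta_Q^{1/q}|Q|^2$. We now **fix** $\gamma=\gamma(n,p,\varepsilon)$ so that this is at most $\lambda'|Q|^2$ for every very thin $Q$.

Put
$$J_Q=\frac1{|Q|^2}\iint_{\text{clear pairs}}|\pi(x)-\pi(y)|\,dx\,dy.$$
If $Q$ is very thin, the pairs in $3Q\times3Q$ with $|\pi(x)-\pi(y)|>J_Q/\lambda'$ have measure at most $2\lambda'|Q|^2<\lambda'|Q||3Q|$. Taking $c=\pi(y)$ for a suitable $y$, we obtain
$$\omega_{\lambda'}(Q)\le J_Q/\lambda'\qquad(Q\text{ very thin}).\tag{4.4}$$

### Stretching a cutoff

**Lemma 5.** *Let $0\le\eta\in C_c^\infty(\mathbb R^n)$, let $e$ be a unit vector, and let $L\ge1$. There is a Lipschitz function $\tilde\eta$ with*
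$$\eta(x)\le\tilde\eta(x)\le\sup_{t\in\mathbb R}\eta(x+te),$$
$$\|\nabla\tilde\eta\|_p\le CL^{1/p}\|\nabla\eta\|_p,\qquad\|\partial_e\tilde\eta\|_p\le CL^{-1/q}\|\nabla\eta\|_p,$$
*where $C=C(n,p)$.*

*Proof.* For $f\ge0$ on $\mathbb R$, define
$$Sf(x)=\sup\Big\{\frac1{2r}\int_{y-r}^{y+r}f:\ r>0,\ |x-y|\le Lr\Big\}.$$
If $Sf(x)>t$ and $U=\{Mf>t\}$, then $M1_U(x)\ge1/L$. Thus $|\{Sf>t\}|\le CL|U|$, and so
$$\|Sf\|_p\le CL^{1/p}\|f\|_p.\tag{4.5}$$

Let $S$ act on each line parallel to $e$, and put $\tilde\eta=S\eta$. The pointwise bounds are immediate. As in Kinnunen's argument [Ki], sublinearity gives
$$|\tilde\eta(\cdot+h)-\tilde\eta|\le S|\eta(\cdot+h)-\eta|\qquad(h\in\mathbb R^n).$$
So $\tilde\eta$ is Lipschitz, and (4.5) gives the bound for $\nabla\tilde\eta$.

By (4.5), the last bound follows once we show that, for $0\le f\in C_c^\infty(\mathbb R)$,
$$|(Sf)'(x)|\le L^{-1}S|f'|(x)\tag{4.6}$$
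wherever $Sf$ is differentiable.

Suppose first that $Sf(x)=f(x)$. The averages with centers $y=x\pm Lr$ equal $f(x)\pm Lrf'(x)+O(r^2)$, so $f'(x)=0$. Since $Sf-f$ has a minimum at $x$, also $(Sf)'(x)=0$.

Suppose next that $Sf(x)>f(x)$. The admissible averages tend to $f(x)$ as $r\to0$, and to $0$ as $r\to\infty$. So the supremum is attained at some $(y,r)$. Put $a(t)=\frac12\int_{-1}^1f(y+t\xi)\,d\xi$. Then $Sf(x+b)\ge a(r+|b|/L)$ for all real $b$, with equality at $b=0$. Using both signs of $b$, we get
$$|(Sf)'(x)|\le\frac{|a'(r)|}L\le\frac1{2rL}\int_{y-r}^{y+r}|f'|.$$
This proves (4.6). ∎

## 5. Proof of Theorem A

**Proposition 6.** *If $|\Omega|\le1$ and $\pi\in L^q(\Omega)$, then $\|\pi^\flat\|_q\le C(n,p,\varepsilon)\|\nabla\pi\|_*$.*

*Proof.* By the Hahn–Banach theorem, there is a matrix field $H\in L^q(\Omega)$ with $\|H\|_q=\|\nabla\pi\|_*$ and
$$\int\pi\operatorname{div}w=\int H:\nabla w\tag{5.1}$$
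for all $w\in W^{1,p}$ with compact support in $\Omega$. Put $h=|H|$, extended by zero. Let $\sigma\in(1,q)$ be the exponent conjugate to $2p$. The parameter $L\ge1$ will be chosen at the end, and no constant below depends on it.

*Step 1: a test field.* Let $Q$ be very thin, and rescale so that $\ell(Q)=1$. Fix $z$ with $0<|z|\le3\sqrt n$. Let $G$ be the set of $x$ for which $(x,x+z)$ is a clear pair. Define
$$\phi=1_G\operatorname{sgn}(\pi(\cdot+z)-\pi),\qquad f=\phi(\cdot-z)-\phi,\qquad v=-z\int_0^1\phi(\cdot-tz)\,dt.$$
The functions $f$ and $v$ are bounded by $C$ and vanish outside $3Q$. They satisfy $\operatorname{div}v=f$, $\int f=0$, and
$$\int\pi f=\int_G|\pi(x+z)-\pi(x)|\,dx.$$

We regularize $v$ without changing its divergence. Take $\chi\in C_c^\infty(B(0,1/2))$ equal to $1$ near $0$, and put
$$\Gamma(x)=\frac{\chi(x)\,x}{|\mathbb S^{n-1}|\,|x|^n}.$$
Then $\operatorname{div}\Gamma=\delta_0-\varphi$ with $\varphi\in C_c^\infty(B(0,1/2))$. Write $\Gamma_L=L^{n-1}\Gamma(L\,\cdot)$ and $\varphi_L=L^n\varphi(L\,\cdot)$, and set
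$$V=\varphi_L*v+\Gamma_L*f.$$
Then $\operatorname{div}V=f$ and $\operatorname{supp}V\subset\overline{4Q}$. The first summand is parallel to $z$ and bounded by $C$. The second is bounded by $C/L$. The Calderón–Zygmund inequality, applied to the second summand, gives $\|\nabla V\|_{2p}\le CL$.

Apply Lemma 5 to $\eta_Q$ with $e=z/|z|$, and put
$$\zeta=\min\big(1,2(1-\tilde\eta)_+\big),\qquad w=\zeta V.$$
Since $\tilde\eta\ge\eta_Q$, the field $w$ has compact support in $\Omega$, and $\nabla\zeta=0$ almost everywhere on $5Q\setminus D_Q$. On every line through a clear pair that is parallel to $z$, we have $\tilde\eta\le1/2$. Hence $\zeta f=f$, and
$$\operatorname{div}w=f+V\cdot\nabla\zeta.$$
By Lemma 5 and (4.1), $\|\nabla\zeta\|_p\le CL^{1/p}\vartheta_Q^{1/q}$, and
$$\|V\cdot\nabla\zeta\|_p\le C\|\partial_e\zeta\|_p+CL^{-1}\|\nabla\zeta\|_p\le CL^{-1/q}\vartheta_Q^{1/q}.$$

*Step 2: the estimate on one cube.* Both $f$ and $\operatorname{div}w$ have integral zero. So (5.1) gives
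$$\int\pi f=\int H:\nabla w-\int_{D_Q}(\pi-m_Q)\,V\cdot\nabla\zeta.$$
By Lemmas 2 and 4, $|\pi-m_Q|\le\Phi$ almost everywhere on $D_Q$. Hölder's inequality yields
$$\int\pi f\le CL\|h\|_{L^\sigma(5Q)}+C\vartheta_Q^{1/q}\Big(L\|h\|_{L^q(D_Q)}+L^{-1/q}\|\Phi\|_{L^q(D_Q)}\Big).$$
Integrate in $z$, use (4.4), and undo the scaling. For every very thin $Q$ we obtain
$$\omega_{\lambda'}(Q)^q\le CL^q\inf_Q\big(M(h^\sigma)\big)^{q/\sigma}+\frac{C\vartheta_Q}{|Q|}\int_{D_Q}\big(L^qh^q+L^{-1}\Phi^q\big).$$

*Step 3: summation and absorption.* It follows that
$$(\pi^\flat)^q\le CL^q\big(M(h^\sigma)\big)^{q/\sigma}+C\sum_Q\frac{1_Q}{|Q|}\,\vartheta_Q\int_{D_Q}\big(L^qh^q+L^{-1}\Phi^q\big).$$
Integrate this inequality. Since $q>\sigma$, the maximal theorem and (4.2) give
$$\|\pi^\flat\|_q^q\le CL^q\|h\|_q^q+CL^{-1}\|\Phi\|_q^q.$$
By Lemmas 2 and 1, $\|\Phi\|_q\le C\|\pi^\sharp\|_q\le C\|\pi^\flat\|_q$. The last norm is finite, because $\pi^\flat\le CM\pi$. Choosing $L=L(n,p,\varepsilon)$ large, we absorb the last term. ∎

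**Proof of Theorem A.** For $g\in W^{1,q}_{\rm loc}(\Omega)$ and $w\in C_c^\infty(\Omega)^n$,
$$\int\pi\operatorname{div}w=\int(\pi-g)\operatorname{div}w-\int\nabla g\cdot w.$$
So (1.2) gives the upper bound.

If $|\Omega|<\infty$ and $\pi\in L^q(\Omega)$, the lower bound follows by scaling from Lemma 3, Lemma 1 and Proposition 6.

In general, assume $\|\nabla\pi\|_*<\infty$. Exhaust $\Omega$ by increasing open sets $\Omega_j\Subset\Omega$, with associated functions $\theta^{(j)}$ and $\rho_j$. We claim that $\rho_j\uparrow\rho$. The sequence is increasing and at most $\rho$. Suppose $\rho_j(x)\to r<\infty$. By (F1), $\theta^{(i)}(x,\rho_j(x))\ge\varepsilon$ for all large $j\ge i$. Letting $j\to\infty$ and then $i\to\infty$, again by (F1), gives $\theta(x,r)\ge\varepsilon$. So $\rho(x)\le r$, which proves the claim.

By the case already proved, there are functions $g_j$ with
$$\|\pi-g_j\|_{L^q(\Omega_j)}+\|\rho_j\nabla g_j\|_{L^q(\Omega_j)}\le C\|\nabla\pi\|_*+1/j.$$
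A subsequence converges weakly in $W^{1,q}_{\rm loc}(\Omega)$ to some $g$. For fixed $i$, lower semicontinuity gives
$$\|\pi-g\|_{L^q(\Omega_i)}+\|\rho_i\nabla g\|_{L^q(\Omega_i)}\le C\|\nabla\pi\|_*.$$
Let $i\to\infty$ and use monotone convergence. ∎

## 6. Proofs of the consequences

**Proof of Theorem B.** The space $\mathring W$ is reflexive, being isometric to a closed subspace of $L^p$. Let $X$ be the kernel of $\operatorname{div}:\mathring W\to L^p(\Omega)$, and let $X_0\subset X$ be the closure of $C^\infty_{c,\sigma}(\Omega)$.

The annihilator $X^\perp$ is the closure of the range of the adjoint, that is, of $\{\nabla\pi:\pi\in L^q(\Omega)\}$. We use de Rham's theorem in the following form [So, Lemma II.2.2.1]: on any domain, a field in $W^{-1,q}_{\rm loc}$ that annihilates $C^\infty_{c,\sigma}$ is the gradient of a function in $L^q_{\rm loc}$. Applied on each component, it gives
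$$X_0^\perp=\{\nabla\pi:\ \pi\in L^q_{\rm loc}(\Omega),\ \|\nabla\pi\|_*<\infty\}.\tag{6.1}$$

By Theorem A, the functions $\pi$ in (6.1) are exactly the sums $\pi_1+g$ with $\pi_1\in L^q$, $g\in W^{1,q}_{\rm loc}$ and $\rho\nabla g\in L^q$. For such a sum, Theorem A also shows that $\operatorname{dist}(\nabla\pi,X^\perp)$ is comparable to
$$\inf_{a\in L^q}\mathcal K_q(g-a)=\inf\big\{\|\rho\nabla(g-b)\|_q:\ b\in L^q\cap W^{1,q}_{\rm loc}\big\}.$$
Thus $X_0^\perp=X^\perp$, or equivalently $X_0=X$, if and only if $(*)$ holds.

If $|\Omega|<\infty$, then $\mathring W=W_0^{1,p}(\Omega)^n$ by Friedrichs' inequality. The truncations $T_jg=\max(-j,\min(g,j))$ belong to $L^q(\Omega)$, and
$$\|\rho\nabla(g-T_jg)\|_q^q=\int_{\{|g|>j\}}|\rho\nabla g|^q\longrightarrow0.$$
So $(*)$ holds. ∎

**Proof of Theorem C.** All the constants are invariant under scaling, so assume $|\Omega|\le1$. Then $\rho\le r_0$. By the closed range theorem, $\mathsf B$ is the best constant in
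$$\inf_c\|\pi-c\|_q\le\mathsf B\|\nabla\pi\|_*,\qquad\pi\in L^q(\Omega).\tag{6.2}$$
Clearly $\mathsf B\ge n^{-1/2}$. The definition of $\mathcal K_s$ gives
$$\inf_c\|\pi-c\|_{L^s(\Omega)}\le(1+\mathsf P_s)\,\mathcal K_s(\pi).\tag{6.3}$$

*Equivalence of (1), (2) and $\mathsf P_q<\infty$.* If $\mathsf P_q<\infty$, then (6.3) and Theorem A give (2), as well as $\mathsf B\le C(1+\mathsf P_q)$.

If (2) holds, the injective map $\nabla:L^q(\Omega)/\mathbb R\to\mathring W^*$ has the closed range (6.1). So (6.2) holds with a finite constant, which is (1).

Suppose (1) holds, and let $g\in W^{1,q}_{\rm loc}(\Omega)$ have median zero. By (6.2) and Theorem A,
$$\|T_jg\|_q\le C\inf_c\|T_jg-c\|_q\le C\mathsf B\|\rho\nabla g\|_q.$$
Letting $j\to\infty$ gives $\mathsf P_q\le C\mathsf B$.

*Condition (4) implies $\mathsf P_s\le s\mathsf I$ for all $s\ge1$.* Let $g$ be smooth with median zero. By Sard's theorem, (4) applies to $\{g>t\}$ and $\{g<-t\}$ for almost every $t>0$. The coarea formula gives
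$$\int|T_jg|^s\le s\mathsf I\int|T_jg|^{s-1}\rho|\nabla g|.$$
Apply Hölder's inequality and let $j\to\infty$. Since $\rho$ is bounded, Meyers–Serrin approximation extends the result to $W^{1,s}_{\rm loc}(\Omega)$.

*If $\mathsf P_s<\infty$ for some $s$, then (4) holds.* If $\mathsf P_1<\infty$, apply that inequality to $T_jg\,|T_jg|$, where $g$ has median zero. This gives $\mathsf P_2\le2\mathsf P_1$. So we may assume $s>1$.

Let $E$ be as in (4). Put $\pi=1_E$, and let $\mu$ be the measure $\rho\,d\mathcal H^{n-1}$ on $\Omega\cap\partial E$. For this $\pi$, each $\omega_{\lambda'}(Q)$ equals $0$ or $1/2$.

Let $Q$ be very thin with $\omega_{\lambda'}(Q)=1/2$. By (4.4), $J_Q\ge\lambda'/2$. The segment joining a clear pair lies in $D_Q$. If exactly one endpoint is in $E$, the segment meets $\partial E\cap D_Q$. Fixing $z=y-x$ and projecting along $z$, we obtain
$$J_Q\le C\ell(Q)|Q|^{-1}\mathcal H^{n-1}(\partial E\cap D_Q)\le C\mu(5Q)/|Q|.$$
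The last step uses $\rho\ge\ell(Q)$ on $D_Q$.

Hence $\{\pi^\flat>0\}\subset\{M\mu\ge c\}$. The weak type $(1,1)$ inequality gives $\|\pi^\flat\|_s^s\le C\mu(\Omega)$. By (6.3) and Lemmas 3 and 1,
$$2^{-s}\min(|E|,|\Omega\setminus E|)\le\inf_c\|1_E-c\|_{L^s(\Omega)}^s\le C_s(1+\mathsf P_s)^s\mu(\Omega).$$
So $\mathsf I\le C_s(1+\mathsf P_s)^s$. Taking $s=q$ completes the proof of the quantitative bounds. ∎

**Proof of Corollary D.**

1. Let $1<p_1<p$. By Hölder's inequality, the normalized $p_1$-capacity is at most a constant times the normalized $p$-capacity raised to the power $p_1/p$. Hence $\rho_{p,\varepsilon}\le\rho_{p_1,\varepsilon_0(n,p_1)}$ for small $\varepsilon$. So condition (4) of Theorem C passes from $p$ to $p_1$.
2. If $p>n$, each point of $\overline B(x,r)$ has capacity at least $cr^{n-p}$ in $B(x,2r)$. Thus $\rho=d$ for small $\varepsilon$. Apply Theorem C and part 1.
3. By part 1, solvability for $p=n$ gives solvability for $p<n$. Under the separation property this implies the John condition [JKK, Theorem 1.1]. The converse is proved in [ADM]. ∎

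**Example.** Solvability does depend on $p$. Inside a ball $B$, take balls $B_j\Subset B$ of radii $t_j$, with disjoint closures, converging to a point of $\partial B$. Obtain $\Omega$ by removing from $B$ a finite $(t_j/j)$-net of each sphere $\partial B_j$.

For $p\le n$ the removed set has capacity zero, so the divergence equation is solvable. On the other hand, $\int_{\partial B_j}d\,d\mathcal H^{n-1}\le C|B_j|/j$. So the equation is not solvable for $p>n$, and (1.1) fails for every $s$. In particular, $\rho$ cannot be replaced by $d$ in Theorems A and C.

## Appendix. Proof of (1.2)

The absorption argument below is in the spirit of Wannebo [Wa]. Fix $u\in C_c^\infty(\Omega)$. For $0<\varepsilon\le1$, put
$$Y(\varepsilon)=\int|u|^p\rho_{p,\varepsilon}^{-p}\le\int|u|^pd^{-p}<\infty.$$
Write $\rho=\rho_{p,\varepsilon}$ and $\rho'=\rho_{p,\varepsilon/C_1}$. For $k\in\mathbb Z$ and an integer $m\ge1$, define
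$$E_k=\{x\in\Omega:2^{-k-1}<\rho(x)\le2^{-k}\},$$
$$\chi_k=\min\big(1,(3-2^k\operatorname{dist}(\cdot,E_k))_+\big),\qquad\zeta_k=\Big(1-\frac1{2m}\sum_{j>k}\chi_j\Big)_+.$$
By (F1) and (F2), $\rho'\le5\cdot2^{-k}$ on $\Omega\cap\operatorname{supp}\chi_k$. Therefore $\zeta_k$ is locally Lipschitz in $\Omega$, with $|\nabla\zeta_k|\le C/(m\rho')$.

At a point of $E_k$, either $\zeta_k\ge1/2$, or $\chi_j>0$ for some $j>k+m$. In the second case $\rho'\le5\cdot2^{-m}\rho$. Apply (F3) to $u\zeta_k$ on the balls $B(y,\rho(y))$, where $y$ runs over a maximal $2^{-k-1}$-separated subset of $E_k$. This gives
$$Y(\varepsilon)\le C2^{-mp}Y(\varepsilon/C_1)+C\varepsilon^{1-p}\sum_k\int_{\{\chi_k=1\}}|\nabla(u\zeta_k)|^p.$$
At any point, the conditions $\chi_k=1$ and $\zeta_k>0$ hold together for at most $2m$ values of $k$. So the last sum is at most $Cm\|\nabla u\|_p^p+Cm^{1-p}Y(\varepsilon/C_1)$.

Take $m=\lceil T/\varepsilon\rceil$ with $T\ge1$. The finite quantity $Y^*=\sup_{0<\varepsilon\le1}\varepsilon^pY(\varepsilon)$ then satisfies
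$$Y^*\le CT\|\nabla u\|_p^p+CT^{1-p}Y^*,\qquad C=C(n,p).$$
Choosing $T$ large proves (1.2). ∎

## References

- [ADM] G. Acosta, R. G. Durán, M. A. Muschietti, *Solutions of the divergence operator on John domains*, Adv. Math. 206 (2006), 373–401.
- [BB] J. Bourgain, H. Brezis, *On the equation div Y = f and application to control of phases*, J. Amer. Math. Soc. 16 (2003), 393–426.
- [CF] Y. Chen, R. L. Frank, J. Xiao, D. Yang, W. Yuan, Y. Zhang, *Sharp fractional capacitary-distance Hardy inequalities*, arXiv:2611.22706.
- [CX] Y. Chen, J. Xiao, D. Yang, W. Yuan, Y. Zhang, *Capacitary trapping and Brownian escape: a sharp Hardy principle for absorbing media*, arXiv:2608.26663.
- [DW] G. Del Nin, B. Wu, *Approximation of divergence-free vector fields vanishing on rough planar sets*, arXiv:2409.09880.
- [Dr] I. Drelichman, *An interpolation result for $A_1$ weights with applications to fractional Poincaré inequalities*, arXiv preprint, 2023.
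- [Du] R. G. Durán, *An elementary proof of the continuity from $L^2_0(\Omega)$ to $H^1_0(\Omega)^n$ of Bogovskii's right inverse of the divergence*, arXiv:1103.3718.
- [DMRT] R. G. Durán, M. A. Muschietti, E. Russ, P. Tchamitchian, *Divergence operator and Poincaré inequalities on arbitrary bounded domains*, Complex Var. Elliptic Equ. 55 (2010), 795–816.
- [Ga] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.
- [HKM] J. Heinonen, T. Kilpeläinen, O. Martio, *Nonlinear Potential Theory of Degenerate Elliptic Equations*, Oxford University Press, 1993.
- [He] J. G. Heywood, *On uniqueness questions in the theory of viscous flow*, Acta Math. 136 (1976), 61–102.
- [JKK] R. Jiang, A. Kauranen, P. Koskela, *Solvability of the divergence equation implies John via Poincaré inequality*, Nonlinear Anal. 101 (2014), 80–88.
- [Ki] J. Kinnunen, *The Hardy–Littlewood maximal function of a Sobolev function*, Israel J. Math. 100 (1997), 117–124.
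- [LS] O. A. Ladyzhenskaya, V. A. Solonnikov, *Some problems of vector analysis and generalized formulations of boundary value problems for the Navier–Stokes equations*, Zap. Nauchn. Sem. LOMI 59 (1976), 81–116.
- [Le] A. K. Lerner, *A pointwise estimate for the local sharp maximal function with applications to singular integrals*, Bull. London Math. Soc. 42 (2010), 843–856.
- [Ma] V. Maz'ya, *Sobolev Spaces*, 2nd ed., Springer, 2011.
- [So] H. Sohr, *The Navier–Stokes Equations: An Elementary Functional Analytic Approach*, Birkhäuser, 2001.
- [Sv] V. Šverák, *On optimal shape design*, J. Math. Pures Appl. 72 (1993), 537–551.
- [Te] R. Temam, *Navier–Stokes Equations: Theory and Numerical Analysis*, 3rd ed., North-Holland, 1984.
- [Wa] A. Wannebo, *Hardy inequalities*, Proc. Amer. Math. Soc. 109 (1990), 85–95.
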